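\documentclass{amsart}
\usepackage[left=3.2cm,right=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BY}{\mathbb{Y}}
\newcommand{\MC}{\mathcal{C}}
\newcommand{\ME}{\mathcal{E}}
\newcommand{\MH}{\mathcal{H}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\oD}{\overline{\Delta}}

\begin{document}

\title{The dimension paradox for hedgehogs of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

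\begin{abstract}
We prove Karpi\'nska's dimension paradox for every hedgehog of every rational map, unless the hedgehog lies in the closure of a Siegel disk. Outside that closure, the end points have Hausdorff dimension two and the remaining points have dimension one. Such hedgehogs exist for every non-Herman rotation number. For quadratic polynomials of high type, we deduce the paradox for the whole post-critical set at every non-Herman rotation number. Cheraghi, DeZotti and Yang had proved it for two classes of rotation numbers whose entries grow like towers of exponentials.
\end{abstract}

\maketitle

\section{Introduction}
Let $f$ be a rational map of degree at least two with an irrationally indifferent fixed point,
\[f(z)=e^{2\pi i\alpha}z+O(z^2),\qquad \alpha\in\R\setminus\mathbb{Q}.\]
We write $\Delta$ for the Siegel disk of $f$ at $0$, and put $\Delta=\{0\}$ if $f$ is not linearisable there. The guiding example is $P_\alpha(z)=e^{2\pi i\alpha}z+z^2$. Its \textit{post-critical set} $\Lambda(P_\alpha)$ is the closure of the orbit of the finite critical value.

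The renormalisation of Inou and Shishikura \cite{IS06} applies to the set $\HT_N$ of numbers of \textit{high type}, whose continued fraction entries are all at least a certain constant $N$. For those numbers Cheraghi \cite{Che17} determined the topology of $\Lambda(P_\alpha)$; see also \cite{SY}. It is a Jordan curve if $\alpha$ is a Herman number. Otherwise it consists of $\partial\Delta$ and uncountably many arcs, the \textit{hairs}, attached to $\partial\Delta$.

For $X\subset\widehat\C$, let $\ME(X)$ be the set of \textit{end points} of $X$, that is, the points of $X$ which are not interior to any arc in $X$. Karpi\'nska \cite{Kar99} discovered that in the Julia set of $\lambda e^z$, $0<\lambda<1/e$, the end points have dimension two while the rest has dimension one. Cheraghi, DeZotti and Yang \cite{CDY} proved that $\dim_H\Lambda(P_\alpha)=2$ for all non-Herman $\alpha\in\HT_N$, and established Karpi\'nska's paradox for two subclasses of $\HT_N$, the jagged and the spiky numbers. In both subclasses the entries satisfy $a_{n+1}\geq e^{a_n}$ for \textit{all} large $n$. A general non-Herman number may have arbitrarily long runs of bounded entries. We show that no growth condition is needed.

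\begin{thm}\label{T:quadratic}
If $\alpha\in\HT_N$ is not a Herman number, then
\[\dim_H\big(\Lambda(P_\alpha)\setminus(\oD\cup\ME(\Lambda(P_\alpha)))\big)=1\qquad\text{and}\qquad\dim_H\ME(\Lambda(P_\alpha))=2.\]
\end{thm}

A Jordan curve has no end points, so within $\HT_N$ the paradox holds exactly for the non-Herman numbers.

Theorem~\ref{T:quadratic} comes from a result with no restriction on the degree or on the entries. By a \textit{hedgehog} of $f$ we mean a compact connected set $K\supsetneq\{0\}$ such that $f(K)\subset K$ and $K$ contains no critical point. This includes all the invariant continua constructed by P\'erez-Marco \cite{PM97}, whatever their size.

\begin{thm}\label{T:main}
Let $f$ be any rational map of degree at least two with an irrationally indifferent fixed point at $0$.
\begin{itemize}
\item[(i)] Every hedgehog $K\not\subset\oD$ satisfies
\[\dim_H\big(K\setminus(\oD\cup\ME(K))\big)=1\qquad\text{and}\qquad\dim_H\big(\ME(K)\setminus\oD\big)=2.\]
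\item[(ii)] The union $\MH(f)$ of the sets $K\setminus(\oD\cup\ME(K))$, over all hedgehogs $K$, has dimension at most one.
\item[(iii)] If the rotation number is not a Herman number, there is a hedgehog $K\not\subset\oD$.
\end{itemize}
\end{thm}

In particular, the paradox holds for every hedgehog at every Cremer fixed point of a rational map. Some global hypothesis is necessary, since Biswas \cite{Bis08} built non-linearisable germs with hedgehogs of dimension one.

Two cases are not settled here. We do not treat the maps in the Inou--Shishikura class which are not rational. Also, for $\alpha\notin\HT_N$ we obtain the paradox for all hedgehogs of $P_\alpha$, but not for the whole of $\Lambda(P_\alpha)$, which contains the critical point. High type enters the proof of Theorem~\ref{T:quadratic} only through the topological conjugacy of \cite{Che17} between $P_\alpha|_{\Lambda(P_\alpha)}$ and an explicit model. For arbitrary $\alpha$, Dudko and Lyubich \cite{DL22} have established a priori bounds, and Lim \cite{Lim26} has proved that $\Lambda(P_\alpha)$ has zero area and announced a description of its topology.

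The proof of Theorem~\ref{T:main} does not use those bounds. We use the sector renormalisation of Douady--Ghys and Yoccoz \cite{Yoc95}, and at each level we take a coordinate which reaches as far from $0$ as possible. A lemma of Benjamini and Schramm \cite{BS01}, applied to the critical values of an iterate, shows that the renormalised maps stay away from the identity. This takes the place of the Inou--Shishikura class. Stronger compactness results were obtained by other means in \cite{DL22} for quadratic polynomials, and in \cite{DLZ26} for polynomials of Zakeri type.

As in \cite{Kar99,CDY}, dimension one comes from confining the hairs to thin regions. In \cite{CDY} the growth condition keeps a point on a hair in the non-linear part of the coordinate at every deep level. In general this happens only at infinitely many levels. We show that the thinness gained at one such level survives the linear levels that follow, and that the contraction at the next such level outweighs all the earlier choices of address.

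\subsection*{Frequently used notations}
\begin{itemize}
\item $z=x+iy$, $T(z)=z+1$, and $B(a,r)$ is the open disk of centre $a$ and radius $r$.
\item $\|x\|$ is the distance from $x$ to $\Z$, and $f^j$ is the $j$-th iterate of $f$.
\item $C$ and $c$ are positive constants which may change from line to line. They depend only on $f$ and on any subscripts shown, and never on the level $n$.
\end{itemize}

\section{Brjuno and Herman numbers}
We use the nearest integer continued fraction. Let $\alpha_0=\|\alpha\|$ and $\alpha_{n+1}=\|1/\alpha_n\|$, and write
\[\alpha\equiv\varepsilon_0\alpha_0 \pmod 1,\qquad 1/\alpha_n=a_n+\varepsilon_{n+1}\alpha_{n+1},\qquad \varepsilon_n=\pm1 .\]
Then $0<\alpha_n<1/2$ and $a_n\geq2$. The set $\HT_N$ is defined by $a_n\geq N$ for all $n$. Put $\beta_n=\alpha_0\cdots\alpha_n$, $q_{-1}=0$, $q_0=1$ and $q_{n+1}=a_nq_n+\varepsilon_nq_{n-1}$. The $q_n$ increase strictly. There are integers $p_n$ and signs $s_n$ with
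\[q_n\alpha-p_n=s_{n+1}\beta_n,\]
and any two consecutive vectors $(q_n,p_n)$ form a basis of $\Z^2$.

\begin{lemma}\label{L:orbit}
For $n\geq1$, the points $j\alpha$, $0\leq j<q_n$, are $\beta_{n-1}/2$-separated and $2\beta_{n-1}$-dense in $\R/\Z$.
\end{lemma}

\begin{proof}
If $0<j<q_n$ and $(j,p)=k(q_{n-1},p_{n-1})+l(q_n,p_n)$, then $k\neq0$ and $|l|\leq|k|$. Hence $|j\alpha-p|\geq\beta_{n-1}-\beta_n$. Next, $j\alpha$ is within $\beta_n$ of $jp_n/q_n$, and $1\leq q_n\beta_{n-1}+q_{n-1}\beta_n\leq\frac32q_n\beta_{n-1}$.
\end{proof}

The Brjuno sums are $\mathcal B(\alpha_n)=\sum_{k\geq n}\alpha_n\cdots\alpha_{k-1}\log(1/\alpha_k)$. For $0<r<1/2$, let $h_r(y)=e^y$ if $y\leq\log(1/r)$, and $h_r(y)=(y+1-\log(1/r))/r$ otherwise. Then $h_r'(y)=\min\{e^y,1/r\}$ and $h_r(y)\geq y+1$. The number $\alpha$ is a \textbf{Herman number} if for every $n\geq0$ there is $k>n$ with
\[h_{\alpha_{k-1}}\circ\dots\circ h_{\alpha_n}(0)\geq\mathcal B(\alpha_k).\]
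This is the condition of Yoccoz \cite{Yoc02}, in the form given in \cite{Che23}.

\section{Two criteria from plane geometry}
The first statement is a special case of McMullen's criterion \cite[Proposition 2.2]{McM87}.

\begin{prop}\label{P:McM}
For $k\geq0$, let $\mathcal K_k$ be a non-empty finite family of disjoint closed disks of radii at most $CL^{-k}$, where $L>1$. Suppose that each disk of $\mathcal K_{k+1}$ lies in a disk of $\mathcal K_k$, and that $\mathcal K_{k+1}$ covers a proportion at least $\delta$ of the area of each disk of $\mathcal K_k$. Then $\bigcap_k\bigcup\mathcal K_k$ has dimension at least $2-\log(1/\delta)/\log L$.
\end{prop}

The second is due to Benjamini and Schramm \cite[Lemma 2.3]{BS01}. For a finite set $Z\subset\C$ and $u\in Z$, let $\varrho_u$ be the distance from $u$ to $Z\setminus\{u\}$.

\begin{prop}\label{P:BS}
For each $\delta\in(0,1)$ there is $c(\delta)$ with the following property. For every finite $Z\subset\C$ and $s\geq2$, and for all but at most $c(\delta)|Z|/s$ points $u\in Z$, there is a disk of radius $\delta\varrho_u$ outside which $B(u,\varrho_u/\delta)$ contains fewer than $s$ points of $Z$.
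\end{prop}

\section{Renormalisation charts}
From here to the end of Section~\ref{S:upper}, $f$ is as in Theorem~\ref{T:main} and has degree $d$. The point $0$ has another preimage, so after a M\"obius conjugation we may assume that $f(\infty)=0$. We say that a meromorphic map \textbf{embeds} a set if it is injective there and omits $0$ and $\infty$. If $f^k\circ\phi$ embeds a set, so does $f^j\circ\phi$ for $0\leq j\leq k$.

Let $\eta=1/100$. By the Koebe distortion theorem we may fix $\rho\geq1000$ such that every univalent function $\phi$ on $B(a,\rho)$ satisfies
\begin{equation}\label{E:Koebe}
|\phi'(z)/\phi'(a)-1|\leq\eta/10\quad\text{on }B(a,100).
\end{equation}
We only consider levels $n$ with $\beta_{n-1}<1/(100\rho)$.

\subsection{Charts and their continuation}
At level $n$ we study maps on vertical half-strips such that, for some $\omega\in\R/\Z$,
\begin{equation}\label{E:chart}
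\phi(z+s_n)=f^{q_{n-1}}(\phi(z)),\qquad \phi(z)e^{-2\pi i\beta_{n-1}z}\to e^{2\pi i\omega}\ \text{ uniformly as }y\to+\infty .
\end{equation}
We call $\omega$ the \textit{direction} of $\phi$, and $\omega+\beta_{n-1}\re z$ the \textit{angle} of $z$. Conjugating $f$ by $z\mapsto\bar z$ and replacing $\phi(z)$ by $\overline{\phi(-\bar z)}$ reverses all the signs $s_n$. So in each proof we may fix one sign. In this section we take $s_n=1$.

\begin{defi}
A \textbf{chart} of level $n$ with \textbf{base} $b\in\R$ is a holomorphic map $\phi$ on $\Sigma_b=\{|x|<10\rho,\ y>b\}$ which satisfies \eqref{E:chart}, such that $f^{q_n}\circ\phi$ embeds every disk of radius $2\rho$ in $\Sigma_b$. A map is \textbf{regular above} $a\in\C$ if, on the $2\rho$-neighbourhood of the ray $a+i[0,\infty)$, it is holomorphic, satisfies \eqref{E:chart}, and embeds every disk of radius $\rho$.
\end{defi}

\begin{lemma}\label{L:compare}
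Let $\phi_1,\phi_2$ be regular above $z_1,z_2$ respectively, with directions $\omega_1,\omega_2$. Assume that either
\begin{itemize}
\item[(i)] $\phi_1(z_1)=\phi_2(z_2)$, or
\item[(ii)] $z_1$ and $z_2$ have the same imaginary part and the same angle.
\end{itemize}
Then there are a holomorphic map $\Theta$ on $\{y>\im z_1-2\}$ commuting with $T$, and a real number $e$ with $\omega_2+\beta_{n-1}e\equiv\omega_1$, such that $\phi_2\circ\Theta=\phi_1$ near the ray above $z_1$, and
\[|\Theta'-1|\leq\eta,\qquad|\Theta(z)-z-e|\leq\eta,\qquad\lim_{y\to\infty}(\Theta(z)-z)=e .\]
In case (i), $|z_2-z_1-e|\leq\eta$. In case (ii), $e=z_2-z_1$.
\end{lemma}

\begin{proof}
Suppose that $\phi_1(\zeta_1)=\phi_2(\zeta_2)=p$, with each $\zeta_k$ within distance $1$ of the corresponding ray. By \eqref{E:Koebe} and \eqref{E:chart}, $\phi_k'$ equals $f^{q_{n-1}}(p)-p$ on $B(\zeta_k,100)$, up to a relative error $\eta/4$. Hence $\Theta=\phi_2^{-1}\circ\phi_1$ is defined on $B(\zeta_1,10)$, satisfies $|\Theta'-1|\leq\eta$, and commutes with $T$. It therefore extends to the strip $|y-\im\zeta_1|<5$.

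On any horizontal strip carrying such a map, the periodic function $\Theta-\id$ has the same mean $e$ on every horizontal line, so $|\Theta-\id-e|\leq\eta$. Thus the displacement does not drift, and the local step can be repeated along the whole ray. In case (i) we start at $z_1$. In case (ii) we start at $\zeta_1=z_1+it$ with $t$ large, where \eqref{E:chart} and Rouch\'e's theorem give $\zeta_2=z_2+it+o(1)$, and we continue both up and down.

A bounded periodic holomorphic function on an upper half-plane tends to its mean. Now \eqref{E:chart} gives $\omega_2+\beta_{n-1}e\equiv\omega_1$, so $e$ is real. In case (ii), $e$ is close to $z_2-z_1$ and congruent to it modulo $1/\beta_{n-1}$, hence equal to it.
\end{proof}

Let $\phi$ be a chart with base $b$. Case (ii), applied to $f^{q_n}\circ\phi$ and $\phi$, gives a univalent map $F$ on $\{y>b+2\rho\}$ which commutes with $T$ and satisfies $\phi\circ F=f^{q_n}\circ\phi$. This is the \textit{renormalisation} of $f$ in the chart. By the Schwarz lemma,
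\begin{equation}\label{E:F}
|F(z)-z-s_{n+1}\alpha_n|,\ |F'(z)-1|\leq\eta\,e^{-2\pi(y-b-2\rho)} .
\end{equation}

\begin{lemma}\label{L:cone}
There is an absolute constant $Y_0\geq100\rho$ such that every chart $\phi$ with base $b$ extends to a neighbourhood of the cone $\{y-b>\max(Y_0,|x|)\}$, and the maps $\phi^j=f^j\circ\phi$, $0\leq j\leq10q_n$, are regular above every point of the cone.
\end{lemma}

\begin{proof}
Let $a$ be in the cone and put $Y=\im a-b$. If $Y_0$ is large, \eqref{E:F} shows that each map $W=T^kF^l$ with $|k|+|l|\leq10Y$ is defined on $\{y-b>Y/2\}$ and is within $\eta$ of the translation by $e(W)=k+ls_{n+1}\alpha_n$. Put $j(W)=kq_{n-1}+lq_n$. As $f$ is invertible near $0$, \eqref{E:chart} extends $\phi$ to the top end of every vertical strip, and there $\phi\circ W=f^{j(W)}\circ\phi$.

If $j(W)\geq0$, the formula $f^{j(W)}\circ\phi\circ W^{-1}$ continues $\phi$ meromorphically to the half-strip $\{|x-e(W)|<5,\ y-b>Y/2\}$. These continuations agree on overlaps, by the identity theorem. Using $W=T^k$ and $W=(T^{-1}F)^k$ for $0\leq k\leq4Y$, we cover $\{|x|<2Y,\ y-b>Y/2\}$.

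Now take $l=2\lceil|\re a|\rceil+30$, and $k$ such that $|\re a+e(W)|\leq1/2$. Then $j(W)\geq(l-|k|)q_n\geq10q_n$. A disk of radius $\rho$ in the $2\rho$-neighbourhood of the ray above $a$ is mapped by $W$ injectively into a disk of radius $2\rho$ in $\Sigma_b$. So $f^{j(W)}\circ\phi=\phi\circ W$ embeds it.
\end{proof}

Put $Y_1=4Y_0$.

\begin{lemma}
Charts of level $n$ exist, and their bases are bounded from below.
\end{lemma}

\begin{proof}
Under $E(z)=e^{2\pi i\beta_{n-1}z}$, the germ $f^{q_{n-1}}$ lifts to a map $A(z)=z+1+O(e^{-2\pi\beta_{n-1}y})$. For $0\leq x\leq1$ and large $y$, put $\Psi(z)=z+x(A(iy)-iy-1)$. Extend $\Psi$ to $|x|<20\rho$ by $\Psi\circ T=A\circ\Psi$. Its Beltrami coefficient is periodic and is $O(e^{-2\pi\beta_{n-1}y})$. Extend the coefficient by zero downwards, and let $Q$ be a quasiconformal solution commuting with $T$. By the Teichm\"uller--Wittich--Belinskii theorem \cite[Chapter V]{LV73}, we may normalise $Q(z)=z+o(1)$ as $y\to+\infty$. Then $E\circ\Psi\circ Q^{-1}$ satisfies \eqref{E:chart}, and is a chart on $\Sigma_b$ for large $b$.

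Fix one chart $\psi$, with base $b_0$, and let $y_0=b_0+Y_1$. Let $\phi$ be a chart with base $b\leq b_0$. By Lemmas~\ref{L:orbit} and \ref{L:compare}(ii), $\phi=\psi^j\circ\Theta$ near $iy_0$, with $j<q_n$ and $|\Theta(iy_0)-iy_0|\leq3$. So $|\phi(iy_0)|$ is bounded above and $|\phi'(iy_0)|$ is bounded below, independently of $\phi$. On $B(iy_0,(y_0-b)/2)$ the map $\phi$ omits $0$, $\infty$ and the poles of $f$. Landau's theorem bounds $y_0-b$.
\end{proof}

\subsection{The deepest charts}
Choose a chart $\phi_n$ of level $n$ whose base is within $1$ of the infimum. Translate its variable vertically so that the base becomes $0$. This multiplies the limit in \eqref{E:chart} by a positive factor, the same for all $\phi_n^j$. Let $F_n$ be the renormalisation in this chart, and let $\MC=\{y>\max(Y_0,|x|)\}$. By Lemma~\ref{L:compare}(i), for $z,z'\in\MC$ and $0\leq j,k\leq10q_n$,
\begin{equation}\label{E:overlap}
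\phi_n^j(z)=\phi_n^k(z')\ \Longrightarrow\ |y-y'|\leq\eta,\quad\|\beta_{n-1}(x-x')+(j-k)\alpha\|\leq\eta\beta_{n-1}.
\end{equation}
In particular, $\phi_n^j$ embeds every subset of $\MC$ of width at most $1/(2\beta_{n-1})$.

Suppressing $n$, put $o_j=\phi_n^j(iY_1)$ and $\lambda_j=|(\phi_n^j)'(iY_1)|$. The \textit{cell} $\phi_n^j(B(iY_1,1/5))$ contains $B(o_j,\lambda_j/6)$. By \eqref{E:overlap} and Lemma~\ref{L:orbit}, any $q_n$ consecutive cells are pairwise disjoint.

\begin{prop}\label{P:max}
There is $R_0\geq1$ such that, for large $n$ and $0\leq j\leq9q_n$, the map $f^{q_n}$ does not embed $B(o_j,R_0\lambda_j)$.
\end{prop}

\begin{proof}
Otherwise there is a sequence of levels $n\to\infty$ and indices $j$ such that $f^{q_n}$ embeds $B(o_j,R\lambda_j)$, with $R\to\infty$. Write $\psi=\phi_n^j$ and $g=f^{q_{n-1}}$. Use the affine coordinate on the dynamical plane in which $\psi(iY_1)=0$ and $\psi(iY_1+1)=1$. Along a subsequence, $\psi$ converges to a univalent map $\psi_\infty$ on $\MC$. The maps $g$ are univalent on disks which exhaust $\C$, so we may assume that they converge to an affine map $A$. We have $\psi_\infty\circ T=A\circ\psi_\infty$.

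By Koebe's theorem, $\psi_\infty'(x+iy)/\psi_\infty'(iy)\to1$ as $y\to\infty$, uniformly for $0\leq x\leq1$. Hence $A=T$ and $\psi_\infty'\to1$. After translating the coordinate, $\psi_\infty(z)=z+o(1)$. Fix $Y>Y_1$ such that $|\psi_\infty-\id|<\eta$ and $|\psi_\infty'-1|<\eta$ for $y\geq Y$. Let $\sigma(y)$ be $0$ for $y\leq Y$, $1$ for $y\geq Y+1$, and affine in between. For $0\leq x\leq1$ and $y\geq-10$, define
\[\Psi_0=\sigma\psi+(1-\sigma)\id,\qquad\Psi(z)=\Psi_0(z)+x\big(g(\Psi_0(iy))-\Psi_0(1+iy)\big).\]
Extend $\Psi$ to $|x|<20\rho$ by $\Psi\circ T=g\circ\Psi$. Above height $Y+1$ we have $\Psi=\psi$. Below that height, $\Psi$ converges with its first derivatives to $\Psi_\infty=\sigma\psi_\infty+(1-\sigma)\id$. The latter is a quasiconformal homeomorphism of $\C$ which commutes with $T$ and is within $\eta$ of the identity.

The Beltrami coefficient of $\Psi$ is periodic. Extended by zero to $y<-10$, it converges to that of $\Psi_\infty$. Let $Q$ be the solution which commutes with $T$ and satisfies $Q(z)=z+o(1)$ as $y\to\infty$. Then $Q\to\Psi_\infty$ uniformly on $\{y\geq-10\}$. So $\widehat\phi=\Psi\circ Q^{-1}$ is holomorphic on $\Sigma_{-5}$, satisfies \eqref{E:chart} with the same limit as $\psi$, and tends to the identity on bounded sets.

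By assumption, $f^{q_n}\circ\widehat\phi$ eventually embeds the part of $\Sigma_{-5}$ below height $Y+10\rho$. It embeds the part above height $Y+2$, where it equals $\phi_n^{j+q_n}\circ Q^{-1}$. Hence $\widehat\phi$ is a chart whose base is $5$ lower than that of $\phi_n$, a contradiction.
\end{proof}

\subsection{Heights and angles}
Let $\Omega_n=\bigcup_{j\leq10q_n}\phi_n^j(\MC)$. Each representation $p=\phi_n^j(z)$ assigns to $p\in\Omega_n$ the height $\im z$ and an angle. By \eqref{E:overlap} and a partition of unity, there are continuous functions
\[y_n:\Omega_n\to\R,\qquad\vartheta_n:\Omega_n\to\R/\Z\]
which agree with all those heights and angles up to $\eta$ and $\eta\beta_{n-1}$ respectively. Put $y_n(0)=+\infty$, and
\[r_n(p)=|f^{q_{n-1}}(p)-p|,\qquad d_n(p,p')=|y_n(p)-y_n(p')|+\|\vartheta_n(p)-\vartheta_n(p')\|/\beta_{n-1}.\]
Suppose that $B(z,1)\subset\MC$, and that $z$ has height $y_n(p)$ and angle $\vartheta_n(p)$ for the map $\phi_n^j$. Then Lemma~\ref{L:compare}(ii) gives $p=\phi_n^j(z')$ with $|z'-z|\leq3\eta$. Together with Lemma~\ref{L:orbit}, \eqref{E:F} and Koebe's theorem, this yields the following facts for points $p\neq0$ with $y_n(p)\geq Y_1$.
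\begin{itemize}
\item[(H1)] We can write $p=\phi_n^j(z)$ with $j<q_n$ and $|x|\leq3$. For $Y\geq Y_1$, the set $\{y_n\geq Y\}$ is a compact neighbourhood of $0$ without critical points, and $\{y_n>Y\}$ is open. So a connected set which contains $0$ and avoids $\{y_n=Y\}$ lies in $\{y_n>Y\}$.
\item[(H2)] For $k<q_n$, the map $f^k$ changes $y_n(p)$ by at most $2\eta$, and adds $k\alpha$ to $\vartheta_n(p)$ up to $2\eta\beta_{n-1}$. If $|y_n(p')-y_n(p)|\leq3/4$, then $d_n(f^k(p),p')\leq3$ for some $k<q_n$.
\item[(H3)] Up to a relative error $\eta$, $r_n(p)$ equals $|(\phi_n^j)'(z)|$, and $r_{n+1}(p)/r_n(p)$ equals $|F_n(z)-z|$. In particular $r_{n+1}(p)\leq\frac35r_n(p)$.
\item[(H4)] Let $1\leq L\leq20$. If $d_n(p,p')\leq L$, then $|p-p'|\leq2Lr_n(p)$. If $|p-p'|\leq Lr_n(p)$, then $d_n(p,p')\leq2L$ and $r_n(p')/r_n(p)\in[0.9,1.1]$. The same holds for any larger $L$, once $n$ and $y_n(p)$ are large in terms of $L$.
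\end{itemize}

\subsection{Consequences of finite degree}
We now use the fact that $f^{q_n}$ has at most $(2d-2)q_n$ critical values, that is, boundedly many per cell.

\begin{lemma}\label{L:small}
As $n\to\infty$, $\max_{j\leq3q_n}\lambda_j/|o_j|\to0$.
\end{lemma}

\begin{proof}
We have $\lambda_j\leq|o_j|$, because $\phi_n^j$ omits $0$. Suppose that $\lambda_j\geq\epsilon|o_j|$ along a sequence of levels, and that $o_j$ converges in $\widehat\C$. If the limit is $\infty$, replace $j$ by $j+1$ and $\epsilon$ by $\epsilon/2$, so that the limit becomes $0$. If the limit is $0$, fix $k\geq1$ with $|e^{2\pi ik\alpha}-1|<\epsilon/10$. Then eventually $o_{j+k}\in B(o_j,\lambda_j/6)$, although the cells are disjoint.

In the remaining case, all these cells eventually contain a fixed disk $B$. Then all iterates of $f$ are injective on $B$ and have pairwise disjoint images. Since $f^{q_n}\circ\phi_n^j=\phi_n^j\circ F_n$, the sets $f^{q_n}(B)$ in our sequence lie in a fixed bounded set and have area at least $\area(B)/2$. This is impossible.
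\end{proof}

\begin{lemma}\label{L:BS}
Every sequence of levels tending to infinity has a subsequence, with indices $j=j(n)\in[q_n,2q_n)$, for which the following holds in the coordinate $\zeta=(p-o_j)/\lambda_j$. There is a fixed bounded domain $X$ which meets $B(0,1/6)$, contains a circle $|\zeta|=R\geq10R_0$, and contains no critical value of $f^{q_n}$.
\end{lemma}

\begin{proof}
Let $S$ be the set of finite critical values of $f^{q_n}$. At least half of the disjoint disks $B(o_j,\lambda_j/6)$, $q_n\leq j<2q_n$, contain at most $4d$ points of $S$. For each of those, choose $u_j\in B(o_j,\lambda_j/20)$ at distance at least $\epsilon\lambda_j$ from $S$, where $\epsilon<1/20$ depends only on $d$. Let $Z$ consist of $S$ and the points $u_j$ and $u_j+\epsilon\lambda_j$. Then $|Z|\leq2dq_n$ and $\varrho_{u_j}=\epsilon\lambda_j$.

Apply Proposition~\ref{P:BS} with $\delta=\epsilon/(20R_0)$ and $s=4d\,c(\delta)+2$. Some $u_j$ is not exceptional. In its coordinate $\zeta$, all but at most $s$ points of $S\cap B(0,19R_0)$ lie in one closed disk of radius $1/100$. Pass to a subsequence along which that disk and those points converge, and remove their limits from $B(0,19R_0)$. What remains is a domain which meets $B(0,1/6)$ and contains a circle $|\zeta|=R\in[10R_0,11R_0]$. Let $X$ be a relatively compact subdomain with the same two properties.
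\end{proof}

In the next two proofs, $j$ and $X$ are given by this lemma and $B$ is the closed disk $|\zeta|\leq R$. By Lemma~\ref{L:small}, $X\cup B$ eventually avoids the fixed point $0$. So for $l\leq q_n$, the inverse branches of $f^l$ on disks in $X$ are univalent and omit $\infty$. Also, for fixed $C$ and $k\leq3q_n$, the disks $B_k=B(o_k,C\lambda_k)$ eventually avoid $0$, and their spherical diameters tend to zero uniformly.

\begin{prop}\label{P:nondeg}
We have $\liminf_{n\to\infty}\sup_{y\geq Y_1}|F_n(z)-z|>0$.
\end{prop}

\begin{proof}
Otherwise, by Vitali's theorem, $F_n\to\id$ locally uniformly on $\{y>2\rho\}$ along a sequence of levels. In the coordinate $\zeta$, $f^{q_n}\to\id$ on $B(0,1/6)$. Suppose that $f^{q_n}\to\id$ near some point of a disk $D\subset X$. The inverse branches near that point extend to $D$, and form a normal family by Koebe's theorem. They therefore tend to the identity on $D$, and so does $f^{q_n}$. As $X$ is connected, $f^{q_n}\to\id$ locally uniformly on $X$.

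It follows that $f^{q_n}$, and hence each $f^l$ with $l\leq q_n$, embeds a fixed domain which meets $B(0,1/6)$ and contains $\partial B$. By Koebe's theorem, $f^l(\partial B)\subset B_{j+l}$ for a suitable $C$. We claim that $f^l(B)\subset B_{j+l}$. If this holds for $l$, then $f^{l+1}(B)$ has small spherical diameter, and its boundary lies in $B_{j+l+1}$. It cannot contain the complement of $B_{j+l+1}$, so it lies in $B_{j+l+1}$.

Thus $f^{q_n}$ has no zero or pole in $B$. By the maximum principle it tends to the identity on $B$, which contradicts Proposition~\ref{P:max}.
\end{proof}

\begin{prop}\label{P:tame}
For every hedgehog $K$ and every $Y\geq Y_1$, we have $K\subset\{y_n>Y\}$ for all large $n$.
\end{prop}

\begin{proof}
Otherwise, by (H1), $K$ meets $\{y_n=Y\}$ along a sequence of levels. By (H2), each $o_k$ with $k\leq2q_n$ is then within $C_Y\lambda_k$ of $K$. By Lemma~\ref{L:small}, these points stay at a definite spherical distance from the critical points. So the branch of $f^{-1}$ sending $o_{k+1}$ to $o_k$ is defined on a spherical disk of fixed radius.

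Let $g_l$ be the branch of $f^{-l}$ sending $o_j$ to $o_{j-l}$, for $l\leq q_n$. Continue it along a fixed path in $X\cap B$ from $B(0,1/6)$ to $\partial B$, and then once around $\partial B$. By Koebe's theorem, all the values obtained lie in $B_{j-l}$, for a suitable $C$. We claim that $g_l$ extends holomorphically to $B$, with $g_l(B)\subset B_{j-l}$. If this holds for $l$, composing with the local branch of $f^{-1}$ defines $g_{l+1}$ on $B$. It omits $\infty$, so the maximum principle gives $g_{l+1}(B)\subset B_{j-l-1}$.

Hence $g_{q_n}$ is univalent on $B$. By the one-quarter theorem its image contains $B(o_{j-q_n},R_0\lambda_{j-q_n})$. This contradicts Proposition~\ref{P:max}.
\end{proof}

\section{Estimates on the changes of coordinates}
Throughout this section $n$ is large.

\subsection{The renormalised maps}
Let $v_n=s_{n+1}(F_n-\id)$, and for $y\geq Y_1$ let $M_n(y)=\max_{\im z=y}|v_n(z)|$. The function $M_n$ is non-increasing, and
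\[\alpha_n\leq M_n(y)\leq\min\{0.51,\ \alpha_n+Ce^{-2\pi y}\}.\]
Let $t_n$ be the largest of $Y_1$ and the imaginary parts of the zeros of $v_n$. This height separates the linear part of the renormalisation from the non-linear part.

\begin{lemma}\label{L:v}
There is $\kappa\geq1$ such that the following hold for $y\geq Y_1$.
\begin{itemize}
\item[(a)] There is $y'\in[y,y+1/2]$ such that $|v_n|\geq cM_n(y)$ on the whole line $\im z=y'$. We call it a \emph{good line} for $y$. Also, $M_n(y+1)\geq cM_n(y)$ and $M_n(y)\geq ce^{-\kappa y}$.
\item[(b)] If $Y_1\leq y'\leq y\leq t_n$, then $M_n(y)\leq Ce^{-2\pi(y-y')}M_n(y')$. If $y=\im z\geq t_n$, then $|v_n(z)/\alpha_n-1|\leq Ce^{-2\pi(y-t_n)}$.
\item[(c)] One can remove from $[Y_1,t_n]$ a bounded number of intervals of bounded length so that, on each remaining horizontal band, $|v_n(z)/(ae^{2\pi ikz})-1|\leq\eta$ for some $a\neq0$ and some integer $k\geq1$.
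\end{itemize}
\end{lemma}

\begin{proof}
As a function of $\xi=e^{2\pi i(z-iY_1)}$, $v_n$ is holomorphic and bounded by $1$ on $|\xi|<100$. By Proposition~\ref{P:nondeg}, its maximum on $|\xi|\leq1$ is at least $c$. By Jensen's formula, its zeros $\xi_1,\dots,\xi_m$ in $|\xi|\leq2$ are bounded in number. By Harnack's inequality,
\[v_n=e^{E(\xi)}\prod_{k=1}^m(\xi-\xi_k),\qquad |E(\xi)|\leq C\ \text{ for }|\xi|\leq3/2 .\]
Choosing $y'$ at a definite distance from the heights of all $\xi_k$, we see that $M_n(y)$, and $|v_n|$ on the line $\im z=y'$, are both comparable to $\prod_k(|\xi|+|\xi_k|)$. This gives (a).

If $t_n>Y_1$, the zero of least modulus has height $t_n$, and its factor gives the first part of (b). For the second part, write $v_n/\alpha_n=e^{E(\xi)-E(0)}\prod_k(1-\xi/\xi_k)$. For (c), remove large neighbourhoods of $Y_1$ and of the heights of the $\xi_k$. The exponent $k$ is the number of zeros above the band.
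\end{proof}

Extend $M_n$ by the constant $M_n(Y_1)$ to $y<Y_1$, and define
\[H_n(y)=\int_{Y_1}^y\frac{dt}{M_n(t)} .\]
This function is convex, and $H_n'\geq1.9$. In particular, a bounded error in its value can be absorbed into its argument. By Lemma~\ref{L:v}(b), for $y\geq Y_1$ and $A\geq1$,
\begin{gather}
M_n(y)\leq A\alpha_n\ \Longrightarrow\ y\geq t_n-C_A,\label{E:M}\\
H_n(y)\leq\frac{C_A}{M_n(y)}\ \text{ if }y\leq t_n+A,\qquad H_n(y)=\frac{y-t_n+O(1)}{\alpha_n}\ \text{ if }y\geq t_n .\label{E:H}
\end{gather}

\subsection{Vertical lines}
A \textbf{vertical line} of level $n+1$ is a curve $p(u)=\psi(x_0+iu)$, $u\geq Y_0+1$, where $\psi=\phi_{n+1}^k$, $k\leq9q_{n+1}$ and $|x_0|\leq3$. The points $x_0+iu$ have a common angle $\vartheta$. By (H1), every point $p\neq0$ with $y_{n+1}(p)\geq Y_1$ lies on such a line.

\begin{prop}\label{P:lines}
There is $Y_2>Y_1$ such that every vertical line of level $n+1$ has the following properties for $u,u'\geq Y_2$. The point $p(u)$ lies in $\Omega_n$, its height $m(u)=y_n(p(u))$ is at least $Y_1$, and
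\begin{itemize}
\item[(a)] $\|\vartheta_n(p(u))-\vartheta\|\leq C\beta_{n-1}$;
\item[(b)] $u\leq H_n(m(u)+C)$;
\item[(c)] $H_n(m(u)-C)-H_n(m(u')+C)\leq|u-u'|$;
\item[(d)] $m(u)\geq m(u')-C$ if $u\geq u'$;
\item[(e)] $m(u)=\alpha_nu+\tau_n+O(1)$ if $u\geq Y_2/\alpha_n$, where $\tau_n\geq t_n-C$ does not depend on the line.
\end{itemize}
\end{prop}

\begin{proof}
Take $s_{n+1}=1$, and drop the index $n$ from $F,v,M,H$. Choose $\phi=\phi_n^j$, $j<q_n$, whose direction is within $3\beta_{n-1}$ of $\vartheta$. By \eqref{E:chart}, for large $u$ we have $p(u)=\phi(\gamma(u))$, where
\[\gamma(u)=x_1+i(\alpha_nu+\tau_n)+o(1),\qquad |x_1|\leq3,\]
and $\tau_n$ depends only on the original bases of $\phi_n$ and $\phi_{n+1}$. Let $Y\geq2Y_1$ be a constant, to be chosen in Step 4, and let $V=\{y\geq Y,\ |x|\leq Y/2\}$. Let $u_0\geq Y_1$ be least such that $\gamma$ continues within $V$ on $[u_0,\infty)$. The constants in Steps 1--3 do not depend on $Y$. In this proof we let $m(u)=\im\gamma(u)$, which changes $m$ by at most $\eta$.

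Let $w=x_0+iu$ with $u\geq u_0$. By (H3) and \eqref{E:Koebe}, $\chi=\phi^{-1}\circ\psi$ is defined on $B(w,10)$, has almost constant derivative there, and satisfies $\chi\circ T=F\circ\chi$. Hence $\gamma'=iv(\gamma)$ up to a relative error $\eta$. The average $\bar\gamma(u)=\int_0^1\chi(w+t)\,dt$ satisfies
\begin{equation}\label{E:average}
\bar\gamma'=iv(\gamma),\qquad|\bar\gamma-\gamma|\leq1 .
\end{equation}

\smallskip
\textit{Step 1.} Let $R=\frac14\min\{u,1/\alpha_n\}$. The map $\psi$ embeds $B(w,R)$. By \eqref{E:overlap} the image omits $f^{q_{n-1}}(p(u))$, whose angle differs from $\vartheta$ by $\beta_{n-1}=\beta_n/\alpha_n$. The one-quarter theorem gives $r_n(p(u))\geq cR\,r_{n+1}(p(u))$, that is, $|v(\gamma(u))|\leq C(\alpha_n+1/u)$. At some time after $u$, the curve $\gamma$ crosses a good line for $m(u)$. Therefore
\begin{equation}\label{E:step1}
M(m(u))\leq C(\alpha_n+1/u).
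\end{equation}

\smallskip
\textit{Step 2.} Let $u\geq u_1:=\max\{u_0,Y_1/\alpha_n\}$. Then $\psi$ embeds $B(w,\rho/\alpha_n)$. By Lemma~\ref{L:compare}(ii), $f^{q_{n-1}}(p(u))=\psi(w')$ with $|w'-w-s_n/\alpha_n|\leq\eta$. Applying \eqref{E:Koebe} at this scale, and also to $\phi$, we find that both $\psi'(w)/\alpha_n$ and $\phi'(\gamma(u))$ equal $s_n(f^{q_{n-1}}(p(u))-p(u))$ up to a relative error $2\eta$. So $|\chi'(w)/\alpha_n-1|\leq1/10$, and $m'(u)\geq\alpha_n/2$.

By \eqref{E:step1} and \eqref{E:M}, $m(u_1)\geq t_n-C$. Lemma~\ref{L:v}(b) now gives $|v(\gamma(u))-\alpha_n|\leq C\alpha_ne^{-\pi\alpha_n(u-u_1)}$. Integrating \eqref{E:average} from infinity, we obtain
\begin{equation}\label{E:step2}
\gamma(u)=i(\alpha_nu+\tau_n)+O(1)\qquad(u\geq u_1).
\end{equation}

\smallskip
\textit{Step 3.} We bound $|\re\gamma|$ on $[u_0,u_1]$. If this interval is non-trivial, \eqref{E:step1} gives $u\leq C/M(m(u))$ on it. Where $m(u)\in[y,y+1]$, we thus have $u\leq C/M(y)$ and $|\gamma'|\leq2M(y)$, so that part of the curve has bounded length. The part above height $t_n$ has speed at most $C\alpha_n$, so it has bounded length too.

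In a band from Lemma~\ref{L:v}(c), the argument of $\gamma'$ is $2\pi k\re\gamma+\mathrm{const}$, up to an error $3\eta$. So there are vertical lines at spacing $1/(2k)$ which can be crossed, alternately, only to the right and only to the left. A sub-arc which stays in the band therefore has width at most $2$.

Call a point \textit{deep} if it lies in a band, at distance more than $1$ from its edges. The non-deep part of the curve has bounded length. A passage from the edge of a band to a deep point uses at least one unit of that length, so only boundedly many visits to the bands reach deep points. With \eqref{E:step2}, this gives $|\re\gamma|\leq C_1$ on $[u_0,\infty)$.

\smallskip
\textit{Step 4.} Fix $Y=2Y_1+2C_1$. If $u_0>Y_1$, then $m(u_0)=Y$, and $\gamma$ crosses a good line for $Y$ at some time $u\geq u_0$. By Lemma~\ref{L:v}(a) and Koebe's theorem, $r_{n+1}(p(u))\geq c\lambda_j$ and $|p(u)-o_j|\leq C\lambda_j$, where $o_j,\lambda_j$ refer to level $n$. Since $f^{q_n}\circ\psi$ embeds $B(w,\frac14\min\{u,1/\beta_n\})$, the map $f^{q_n}$ embeds a disk of radius $c\min\{u,1/\beta_n\}\lambda_j$ about $p(u)$. By Proposition~\ref{P:max}, $u$ is bounded. So $u_0\leq Y_2$ for a constant $Y_2>Y_1$.

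\smallskip
Now (a) follows from Step 3, and (e) follows from Step 2, since $\alpha_nu_1\leq Y_2$. For $u\geq Y_2/\alpha_n$, (b) follows from (e) and \eqref{E:H}. For smaller $u$, \eqref{E:step1} gives $u\leq C/M(m(u))\leq H(m(u)+C)$. By \eqref{E:average}, the function $H(\im\bar\gamma(u)-1)$ is $1$-Lipschitz, which gives (c).

For (d), choose $A$ so that $m'>0$ wherever $m\geq t_n+A$. If $m(u)\geq t_n+A$, then $m(u')\leq m(u)$. Otherwise (b) and (c) give $H(m(u')-C)\leq2H(m(u)+C)$. By \eqref{E:H} and convexity, the right side is at most $H(m(u)+C')$.
\end{proof}

Next we show that level $n+1$ reaches down to a bounded height of level $n$. The proof bounds a sum of Schwarzian derivatives by an area, an idea of Graczyk and \'Swi\k{a}tek \cite{GS03}.

\begin{prop}\label{P:special}
For some $k\leq5q_{n+1}$, the vertical line $\phi_{n+1}^k(iu)$ satisfies $m(Y_2)\leq C$. On this \emph{special line}, $u\geq H_n(m(u)-C)$ for all $u\geq Y_2$. Moreover, $\tau_n=t_n+O(1)$.
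\end{prop}

\begin{proof}
The last two statements follow from the first, by Proposition~\ref{P:lines}(c),(e) and \eqref{E:H}. Let $P_k=\phi_{n+1}^{kq_n}(iY_2)$ for $0\leq k\leq a_n+3$. Suppose that $m=\min_ky_n(P_k)$ tends to infinity along a sequence of levels.

The angles of the $P_k$ are within $3\beta_{n-1}$ of each other. By Proposition~\ref{P:lines}(a) there is a single map $\phi=\phi_n^j$, $j<q_n$, with $P_k=\phi(z_k)$ and $|\re z_k|\leq C$. By injectivity, $z_{k+1}=F_n(z_k)$. Put $e_k=F_n(z_k)-z_k$. The sets $\phi_{n+1}^{kq_n}(B(iY_2,1/5))$ are disjoint by \eqref{E:overlap}, so the disks $B(z_k,|e_k|/6)$ are disjoint. Comparing with an integral over a half-strip,
\begin{equation}\label{E:area}
\sum_k|e_k|^2e^{-2\pi\im z_k}\leq Ce^{-2\pi m}.
\end{equation}
Fix $R\geq3$ and put $G_k(\zeta)=(F_n^k(z_0+e_0\zeta)-z_k)/e_k$. We show by induction that, far enough along the sequence, $G_k$ is defined on $B(0,R)$ with $|G_k'|\leq2$, for all $k\leq a_n+1$.

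If this holds for the smaller indices, then $G_k$ is defined and univalent on $B(0,R)$. By \eqref{E:F}, the Schwarzian derivative of $F_n$ is $O(e^{-2\pi y})$. The chain rule and \eqref{E:area} then bound the Schwarzian derivative of $G_k$ by $C_Re^{-2\pi m}$ on all of $B(0,R)$. So $G_k$ is a M\"obius map applied to a quotient of two solutions of $\xi''+\frac12(SG_k)\xi=0$, which are $C^1$-close to $\zeta$ and to $1$ on $B(0,R)$. Also, $G_k$ fixes $0$ and $1$, and sends $1+e_1/e_0=2+o(1)$ to $1+e_{k+1}/e_k=2+o(1)$. Hence the M\"obius map is close to the identity, and $|G_k'|\leq2$.

For $k=a_n+1$, it follows that $f^{kq_n}\circ\phi=\phi\circ F_n^k$ embeds $B(z_0,R|e_0|)$. As $kq_n\geq q_{n+1}$, the map $f^{q_{n+1}}$ embeds $B(P_0,R\,r_{n+1}(P_0)/5)$. For large $R$ this contradicts Proposition~\ref{P:max} at level $n+1$.
\end{proof}

\begin{cor}\label{C:levels}
There are constants $C_*\geq1$ and $Y_*\geq Y_2+1$ such that the following hold for $p\neq0$.
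\begin{itemize}
\item[(a)] If $y_{n+1}(p)\geq Y_*$, then $y_{n+1}(p)\leq H_n(y_n(p)+C_*)$ and $\|\vartheta_{n+1}(p)-\vartheta_n(p)\|\leq C_*\beta_{n-1}$.
\item[(b)] If $y_n(p)\geq t_n+C_*$, then $p\in\Omega_{n+1}$ and $y_{n+1}(p)\geq H_n(y_n(p)-C_*)$.
\item[(c)] If $y_n(p)\geq Y_*$, then $B(p,10r_n(p))$ contains a disk of radius $c\,r_n(p)$ on which $y_{n+1}\geq H_n(y_n(p)-C_*)$.
\item[(d)] Let $y\geq Y_1$, and let $I\subset\R/\Z$ be an arc of length $\beta_{n-1}$. The set of values $\vartheta_{n+1}(p)\in I$, over all $p$ with $y_{n+1}(p)\geq Y_*$ and $y_n(p)\leq y$, can be covered by $C/M_n(y)$ arcs of length $\beta_n$.
\end{itemize}
All four remain true, with the same $C_*$, if $Y_*$ is increased.
\end{cor}

\begin{proof}
Part (a) restates Proposition~\ref{P:lines}(a),(b).

(b) Join $p$ to $0$ by a vertical line of level $n$. Points with $y_{n+1}=Y_2/\alpha_n+1$ have $y_n\leq t_n+C$, by Propositions~\ref{P:lines}(e) and \ref{P:special}. For large $C_*$ the line avoids them, so $y_{n+1}(p)>Y_2/\alpha_n+1$ by (H1). Now use Proposition~\ref{P:lines}(e) and \eqref{E:H}.

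(c) Let $y=y_n(p)$. The special line crosses a good line for $y$ at some time $u\geq H_n(y-C)$. For large $Y_*$, this gives $u\geq c/M_n(y)$. By (H2), some iterate $f^l$, $l<q_n$, moves the crossing point to a point $p'$ with $d_n(p',p)\leq3$. Then $p'=\psi(iu)$ with $\psi=\phi_{n+1}^{k+l}$, and $|\psi'(iu)|\geq cM_n(y)r_n(p)$ by (H3). For a small constant $\epsilon$, the map $\psi$ embeds $B(iu,\epsilon/M_n(y))$. The image contains a disk of radius $c\epsilon\,r_n(p)$ about $p'$. On it, $y_{n+1}\geq u-\epsilon/M_n(y)-\eta\geq H_n(y-C-2)$.

(d) Take such points with $10\beta_n$-separated angles. The vertical lines through them can all be read in one map $\phi_n^j$, as curves in $|x|\leq C_1$. They all cross one good line for $y+1$. By \eqref{E:overlap}, the unit disks of level $n+1$ about the crossing points have disjoint images. Read in $\phi_n^j$, those images contain disks of radius $cM_n(y)$, centred on a segment of bounded length. So there are at most $C/M_n(y)$ points.
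\end{proof}

\section{Hedgehogs and their hairs}
For a hedgehog $K$, let $\ell_n=\ell_n(K)=\min_Ky_n$. By Proposition~\ref{P:tame}, this is defined for large $n$ and tends to infinity.

\begin{lemma}\label{L:lowest}
If $Y_*$ is large enough, there is $n_0$, depending only on $f$, such that the following hold for $n\geq n_0$.
\begin{itemize}
\item[(a)] If a hedgehog lies in $\{y_n\geq Y_*\}$, then it lies in $\{y_{n+1}\geq Y_*\}$, and $\ell_{n+1}\leq H_n(\ell_n+C_*)$.
\item[(b)] There is a hedgehog with $\ell_n=Y_*$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose that $K$ has a point with $y_{n+1}=Y_*$. By (H2), some point of $K$ is at $d_{n+1}$-distance at most $3$ from the point $p(Y_*)$ of the special line. By (H3) and (H4), $Y_*\leq\ell_n\leq m(Y_*)+12$. Proposition~\ref{P:special} then gives $Y_*\geq H_n(Y_*-C)\geq1.9(Y_*-C-Y_1)$, which is false for large $Y_*$. So $K\subset\{y_{n+1}>Y_*\}$ by (H1). The inequality follows from Corollary~\ref{C:levels}(a).

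(b) For $0<\lambda<1$, the map $\lambda f$ has an attracting fixed point at $0$. Its Koenigs coordinate gives a continuous increasing family of forward invariant closed disks about $0$, the largest of which contains a critical point \cite[Lemma 8.5]{Mil06}. By (H1), one of these disks lies in $\{y_n\geq Y_*\}$ and meets $\{y_n=Y_*\}$. Take a Hausdorff limit as $\lambda\to1$.
\end{proof}

By (H3), $r_n\to0$ uniformly on any hedgehog $K$. As $K$ is connected, it has points of every height $y\geq\ell_n$. So (H2) and (H4) give
\begin{equation}\label{E:near}
\sup\{\operatorname{dist}(p,K): y_n(p)\geq\ell_n\}\to0\quad\text{as }n\to\infty .
\end{equation}
By Corollary~\ref{C:levels}(a), $\vartheta_n$ converges uniformly on $K\setminus\{0\}$ to a continuous function $\vartheta$. Whenever $K\subset\{y_n\geq Y_*\}$ and $n\geq n_0$, we have
\begin{equation}\label{E:theta}
\|\vartheta-\vartheta_n\|\leq2C_*\beta_{n-1}.
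\end{equation}

\subsection{Existence}
The Herman condition enters through the growth of heights, as in \cite{Che17,SY}.

\begin{proof}[Proof of Theorem~\ref{T:main}(iii)]
Suppose that every hedgehog lies in $\oD$. We show that $\alpha$ is a Herman number. Let $n\geq n_0$. By Lemma~\ref{L:lowest}(b), $\Delta$ is a Siegel disk and has a point with $y_n<Y_*+1$. So some invariant closed disk $K\subset\Delta$ has $\ell_n(K)=Y_*+1$.

By \eqref{E:near}, $\{y_k\geq\ell_k\}\subset\Delta$ for large $k$. Zeros of $v_k$ give periodic points other than $0$, so $t_k\leq\ell_k+1$. Lemma~\ref{L:lowest}(a) and \eqref{E:H} then give $\ell_k\geq\alpha_k\ell_{k+1}+t_k-C$. By Lemma~\ref{L:v}, $\alpha_k\geq cM_k(t_k)\geq ce^{-\kappa t_k}$. Iterating,
\[\kappa\ell_k\geq\mathcal B(\alpha_k)-C\qquad\text{for large }k .\]
On the other hand, $H_k'(y)\leq\min\{Ce^{\kappa y},1/\alpha_k\}\leq h_{\alpha_k}'(\kappa y+C)$ for $y\geq Y_1$. Hence $\kappa\ell_{k+1}\leq h_{\alpha_k}(\kappa\ell_k+C)$ for all $k\geq n$. We have $h_r'\geq2$ on $[1,\infty)$. So for a large constant $C'$, the numbers $L_k=\kappa\ell_k+C'$ satisfy
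\[L_{k+1}\leq h_{\alpha_k}(L_k)\ \text{ for }k\geq n,\qquad L_k\geq\mathcal B(\alpha_k)\ \text{ for large }k.\]
The number $L=L_n=\kappa(Y_*+1)+C'$ does not depend on $n$. Given $n'\geq0$, choose $n\geq\max\{n_0,n'+L\}$. Then $h_{\alpha_{n-1}}\circ\dots\circ h_{\alpha_{n'}}(0)\geq L$, and so $h_{\alpha_{k-1}}\circ\dots\circ h_{\alpha_{n'}}(0)\geq\mathcal B(\alpha_k)$ for large $k$.
\end{proof}

\subsection{Hairs}
Fix a hedgehog $K$. The next lemma says that points outside $\oD$ visit the non-linear part infinitely often.

\begin{lemma}\label{L:nonlinear}
If $X\subset K\setminus\oD$ is compact and non-empty, then $\liminf_n(\max_Xy_n-t_n)=-\infty$.
\end{lemma}

\begin{proof}
Let $m_n=\max_Xy_n$, and suppose that $m_n\geq t_n-A$ for large $n$, with $A\geq0$. By Corollary~\ref{C:levels}(a), $m_{n+1}\leq H_n(m_n+C_*)$. Put $R=A+10C_*$ and $W_n=\{y_n>m_n+R\}$. By Corollary~\ref{C:levels}(b), on $W_n$ we have
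\[y_{n+1}\geq m_{n+1}+1.9(R-2C_*)\geq m_{n+1}+R+1 .\]
So $W_n\cup f(W_n)\subset W_{n+1}$. The union of the $W_n$, over large $n$, is open and forward invariant. It omits $\infty$ and all its iterated preimages, so it lies in the Fatou set. Vertical lines join the points of $\{y_n>m_n+R+1\}$ to $0$ within $W_n$, so those points lie in $\Delta$. By (H4), the distance from $X$ to $\Delta$ is at most $C_R\max_Xr_n$, which tends to zero. This is a contradiction.
\end{proof}

We order the points of a hair by their heights. This is the analogue of the speed ordering in \cite{RRRS}.

\begin{prop}\label{P:order}
Let $\Gamma\subset K\setminus\oD$ be a non-degenerate continuum. Then $\vartheta$ is constant on $\Gamma$, and $\Gamma$ is an arc. For every interior point $p$ of $\Gamma$ there is $p'\in\Gamma$ such that $D_n=y_n(p)-y_n(p')$ satisfies, for large $n$,
\begin{equation}\label{E:gap}
D_{n+1}\geq H_n(y_n(p)-C)-H_n(y_n(p')+C),\qquad D_{n+1}\geq\tfrac32D_n>0 .
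\end{equation}
\end{prop}

\begin{proof}
If $\vartheta$ is not constant, $\vartheta(\Gamma)$ contains an arc of length $\beta_{n-1}$ for all large $n$. With $m_n=\max_\Gamma y_n$, Corollary~\ref{C:levels}(d) and \eqref{E:theta} give $\beta_{n-1}\leq C\beta_n/M_n(m_n)$. By \eqref{E:M}, $m_n\geq t_n-C$, contrary to Lemma~\ref{L:nonlinear}.

Now let $p,p'\in\Gamma$ be arbitrary, and let $n\geq n_1$, where $n_1$ is large in terms of $K$. Write $p=p(u)$ on a vertical line of level $n+1$, and put $u'=u-D_{n+1}$. By \eqref{E:theta}, $d_{n+1}(p',p(u'))\leq C$. By (H3) and (H4), $|y_n(p')-m(u')|\leq C$. Proposition~\ref{P:lines}(d) shows that, for a large constant $C_0$, $D_n>C_0$ implies $D_{n+1}>0$. In that case Proposition~\ref{P:lines}(c) gives the first inequality in \eqref{E:gap}. Hence $D_{n+1}\geq1.9(D_n-2C)\geq\frac32D_n$.

Write $p'\prec p$ if $D_n>C_0$ for some $n\geq n_1$. This is equivalent to $D_n\to+\infty$, so the relation is transitive and asymmetric. It is open in $\Gamma\times\Gamma$. If $p$ and $p'$ are not comparable, then $d_n(p,p')$ is bounded, so $p=p'$ by (H4). Thus $\prec$ is a linear order whose open intervals are open in $\Gamma$. By compactness, it induces the topology of $\Gamma$. A non-degenerate metric continuum with an order topology is an arc, whose end points are the least and the greatest element. So every interior point $p$ has some $p'\prec p$.
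\end{proof}

\section{Dimension of the hedgehogs}
As in \cite{CDY}, we apply McMullen's criterion to a nest built from the renormalisation levels. We group the levels so that a definite loss of area occurs only together with a large contraction.

\begin{prop}\label{P:lower}
If $K\not\subset\oD$ is a hedgehog, then $K\setminus\oD$ contains an arc and has dimension two.
\end{prop}

\begin{proof}
As $K$ is a continuum, every neighbourhood in $K$ of a point of $K\setminus\oD$ contains a non-degenerate continuum. So $K\setminus\oD$ contains an arc, by Proposition~\ref{P:order}.

Let $R=5C_*+50$. Call $p\neq0$ \textit{$n$-high} if $y_n(p)\geq\ell_n+R$, and let $B_n(p)$ be the closed disk of centre $p$ and radius $10r_n(p)$. By (H4), $y_n\geq\ell_n+R-20$ on $B_n(p)$. By Lemma~\ref{L:lowest}(a),
\begin{equation}\label{E:high}
H_n(\ell_n+R-20-C_*)\geq\ell_{n+1}+R .
\end{equation}
We use the following packing fact. Let $B$ be a closed disk of $k$-high points, on which $10r_k$ is at most $3/4$ of the radius of $B$. Then $B$ contains finitely many disjoint disks $B_k(p')$, $p'\in B$, of total area at least $\area(B)/144$. To see this, apply Vitali's covering lemma to the concentric disk of a quarter of the radius.

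Fix a large $L$, and an integer $J$ with $(3/5)^J\leq1/L$. Call a level $n$ \textit{fast} if $\alpha_n<1/(2L)$, and \textit{slow} otherwise. Consider only levels which are large in terms of $K$ and $L$. At a fast level, $r_{n+1}\leq r_n/L$ on $\{y_n\geq\ell_n\}$. At a slow level, $t_n$ is bounded in terms of $L$, by Lemma~\ref{L:v}(b). So Corollary~\ref{C:levels}(b) and \eqref{E:high} show that every point with $y_n\geq\ell_n+R-20$ is then $(n+1)$-high.

Let $p$ be $n$-high. If the levels $n,\dots,n+J-1$ are all slow, $B_n(p)$ consists of $(n+J)$-high points, and we pack it with disks $B_{n+J}(p')$. Otherwise let $k<n+J$ be the first fast level from $n$ on. If $k>n$, we first pack $B_n(p)$ with disks $B_k(p')$. By Corollary~\ref{C:levels}(c) and \eqref{E:high}, each disk $B_k(p')$ (or $B_n(p)$ itself, if $k=n$) contains a disk of comparable radius consisting of $(k+1)$-high points. For large $L$, we pack that disk with disks $B_{k+1}(p'')$.

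In both cases the new disks are centred at high points of a deeper level, and their radii are at most $2/L$ times that of $B_n(p)$. They cover a proportion at least $\delta$ of its area, where $\delta>0$ does not depend on $L$.

By Proposition~\ref{P:order}, there is $p\in K\setminus\oD$ with $y_n(p)-\ell_n\to\infty$. For large $n$ it is $n$-high, and $B_n(p)$ is disjoint from $\oD$. Starting from this disk, we repeat the construction. The resulting nest shrinks to a subset of $K$, by \eqref{E:near}. By Proposition~\ref{P:McM}, $\dim_H(K\setminus\oD)\geq2-\log(1/\delta)/\log(L/2)$. Let $L\to\infty$.
\end{proof}

\section{Dimension of the hairs without the end points}\label{S:upper}
A point of $\MH(f)$ is interior to an arc in $K\setminus\oD$, for some hedgehog $K$. We first show that it has a companion with the same angle and much smaller heights.

\begin{lemma}\label{L:ratio}
Let $p\in\MH(f)$, and let $p'$ be given by Proposition~\ref{P:order}. Write $y_n=y_n(p)$ and $y_n'=y_n(p')$. Then $y_n\leq t_n$ for infinitely many $n$, and $y_n'/y_n\to0$. For large $n$,
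\begin{equation}\label{E:growth}
y_{n+1}\geq\tfrac32y_n,\qquad y_{n+1}\geq c/M_n(y_n).
\end{equation}
\end{lemma}

\begin{proof}
The first statement follows from Lemma~\ref{L:nonlinear}. Let $\sigma_n=y_n'/D_n$, and put $a=y_n'+C$, where $C\geq C_*$ is as in \eqref{E:gap}. By convexity and Corollary~\ref{C:levels}(a),
\[D_{n+1}\geq H_n'(a)(D_n-2C),\qquad y_{n+1}'\leq H_n(a),\qquad\text{so}\qquad\sigma_{n+1}\leq\frac{H_n(a)}{H_n'(a)(D_n-2C)} .\]
We always have $H_n(a)\leq aH_n'(a)$. Therefore
\[1+\sigma_{n+1}\leq\frac{1+\sigma_n}{1-2C/D_n} .\]
When $y_n\leq t_n$, \eqref{E:H} gives $H_n(a)\leq C'H_n'(a)$, and so $\sigma_{n+1}\leq C'/(D_n-2C)$. Thus $\sigma_n$ tends to zero along a subsequence. Since $\sum1/D_n<\infty$, the last display shows that $\sigma_n\to0$.

It follows that $D_n/y_n\to1$, so $y_{n+1}\geq D_{n+1}\geq1.9(D_n-2C)\geq\frac32y_n$. Finally, by Lemma~\ref{L:v}(a),
\[D_{n+1}\geq H_n(y_n-C)-H_n(y_n-C-1)\geq c/M_n(y_n).\qedhere\]
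\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(i) and (ii)]
Fix $\epsilon\in(0,1)$. For $l\geq n_0$, let $X_l$ be the set of $p\in\MH(f)$ for which the hedgehog containing $p$ and $p'$ lies in $\{y_l\geq Y_*\}$, and for which \eqref{E:growth} and $y_n'\leq\epsilon y_n/\kappa$ hold for all $n\geq l$. By Lemma~\ref{L:ratio}, $\MH(f)=\bigcup_lX_l$. For integers $n\geq l$ and $m$, let
\[X_{l,n,m}=\{p\in X_l:\ y_n(p)\leq t_n,\ \ m-1<y_n(p)\leq m\}.\]
Every point of $X_l$ lies in such sets with arbitrarily large $m$. By \eqref{E:growth}, the set $X=X_{l,n,m}$ is empty unless $n\leq l+3\log m$. Assume that $X$ is non-empty.

\smallskip
\textit{The angles.} Cover $\vartheta(X)$ by $\lceil1/\beta_{l-1}\rceil$ arcs of length $\beta_{l-1}$, and refine the cover one level at a time. For $l\leq k<n$, every point of $X$ satisfies $1/M_k(y_k)\leq Cy_{k+1}\leq Cm$. Apply Corollary~\ref{C:levels}(d) with $y=\sup_Xy_k$, and use \eqref{E:theta}. Each arc of length $\beta_{k-1}$ is replaced by at most $Cm$ arcs of length $\beta_k$.

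At level $n$ we apply Corollary~\ref{C:levels}(d) to the companions $p'$ instead. They have the same values of $\vartheta$, and heights at most $\epsilon m/\kappa$. By Lemma~\ref{L:v}(a), each arc is replaced by at most $Ce^{\epsilon m}$ arcs of length $\beta_n$. So for $m$ large in terms of $l$ and $\epsilon$, the number of arcs of length $\beta_n$ needed to cover $\vartheta(X)$ is at most
\[C_l(Cm)^{3\log m}e^{\epsilon m}\leq e^{2\epsilon m}.\]

\smallskip
\textit{The heights.} Put $M=M_n(m)$. Since $m\leq t_n+1$, Lemma~\ref{L:v}(b) gives $M\leq Ce^{-2\pi m}$. By Corollary~\ref{C:levels}(a) and \eqref{E:H}, $y_{n+1}\leq H_n(m+C_*)\leq C/M$ on $X$.

Split $X$ according to the arc containing $\vartheta$ and the integer part of $y_{n+1}$. There are at most $Ce^{2\epsilon m}/M$ pieces, each of bounded $d_{n+1}$-diameter. By (H4) and (H3), a piece containing $p$ has Euclidean diameter at most
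\[Cr_{n+1}(p)\leq CMr_n(p)\leq CMr_l(p)\leq C_lM .\]
The sum of the diameters to the power $1+\epsilon$ is therefore at most
\[C_l\,e^{2\epsilon m}M^\epsilon\leq C_l\,e^{-4\epsilon m}.\]

\smallskip
Sum over $l\leq n\leq l+3\log m$ and $m\geq m_0$, and let $m_0\to\infty$. We conclude that $X_l$ has zero $(1+\epsilon)$-dimensional Hausdorff measure. This proves (ii).

Let $K\not\subset\oD$ be a hedgehog. By Proposition~\ref{P:lower}, the set $K\setminus(\oD\cup\ME(K))$ contains an open arc, so by (ii) it has dimension one. As $K\setminus\oD$ has dimension two, so does $\ME(K)\setminus\oD$. This proves (i).
\end{proof}

\section{The post-critical set}
To prove Theorem~\ref{T:quadratic}, we show that every interior point of a hair of $\Lambda(P_\alpha)$ belongs to $\MH(P_\alpha)$. This is a topological statement, which we check in the model of Cheraghi. For $0<r\leq1/2$ and $\im w\geq-1$, let
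\[\BY_r(w)=r\re w+\frac{i}{2\pi}\log\left|\frac{e^{-3\pi r}-e^{-\pi ri}e^{-2\pi riw}}{e^{-3\pi r}-e^{\pi ri}}\right| .\]
We use the following facts. The first three are from \cite{Che23}, and the last is from \cite{Che17}.
\begin{itemize}
\item[(M1)] The map $\BY_r$ fixes $0$, is $0.9$-Lipschitz, and sends vertical lines increasingly into vertical lines.
\item[(M2)] The model is a homeomorphism $\mathbb T_\alpha$ of the boundary $\mathbb A_\alpha$ of a compact star-like set. Each non-zero point of $\mathbb A_\alpha$ has the form $\overline{e^{2\pi iw_{-1}}}$, and has a trajectory $(w_n)_{n\geq-1}$ in $\{\im w\geq-1\}$. Here $w_{n-1}$ equals $\BY_{\alpha_n}(w_n)$, up to an integer translation and, if $\varepsilon_n=+1$, the reflection $w\mapsto-\bar w$. The real parts of the trajectory depend only on $\re w_{-1}$. The point $1\in\mathbb A_\alpha$ has the trajectory $w_n=0$.
\item[(M3)] Given $b_{-1}>0$, define $b_n$ by $\BY_{\alpha_n}(ib_n)=ib_{n-1}$. The points of $\mathbb A_\alpha$ with $\im w_n\geq b_n-1$ for all $n\geq0$, together with $0$ if $0\in\mathbb A_\alpha$, form a closed set invariant under $\mathbb T_\alpha$. It omits $1$, since $b_n\to\infty$.
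\item[(M4)] For $\alpha\in\HT_N$, the map $P_\alpha$ on $\Lambda(P_\alpha)$ is topologically conjugate to $\mathbb T_\alpha$ on $\mathbb A_\alpha$. If $\alpha$ is not a Herman number, $\Lambda(P_\alpha)\setminus\oD$ is non-empty. Its components are half-open arcs landing on $\oD$, and they correspond to radial segments.
\end{itemize}

\begin{lemma}\label{L:model}
Let $z'\in\mathbb A_\alpha\setminus\{0\}$ and $0<\lambda<1$. The points $tz'\in\mathbb A_\alpha$ with $0<t\leq\lambda$ lie in a closed invariant set which omits $1$.
\end{lemma}

\begin{proof}
Let $G_r(t)=\im\BY_r(it)$. We first show that, for $t\geq0$ and $\im w\geq-1$,
\begin{equation}\label{E:model}
\im\BY_r(w+it)-\im\BY_r(w)\leq G_r(t)+1 .
\end{equation}
Put $a=e^{-3\pi r}$, $\mu=e^{2\pi rt}$ and $\xi=e^{-\pi ri}e^{-2\pi riw}$. Then $a/|\xi|\leq e^{-\pi r}\leq1-\pi r/2$, so
\[\frac{|\mu\xi-a|}{|\xi-a|}\leq1+\frac{2(\mu-1)}{\pi r} .\]
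Also $|e^{\pi ri}-a|\leq4\pi r$, so $e^{2\pi G_r(t)}\geq\max\{1,(\mu-1)/(4\pi r)\}$. The quotient above is thus at most $9e^{2\pi G_r(t)}$, which gives \eqref{E:model}.

Let $(w_n')$ be the trajectory of $z'$. The trajectory of $tz'$ is $w_n=w_n'+iD_n$, with $D_{-1}\geq D:=\frac1{2\pi}\log(1/\lambda)$. By (M1), $D_n\geq0.9^{-n-1}D$. Fix $k$ with $0.9^{-k-1}D\geq11$, and choose $b_{-1}>0$ so small that $b_n\leq\min\{D,1\}$ for $n\leq k$. Then $D_n\geq b_n$ for $n\leq k$, and $D_k\geq b_k+10$.

If $D_{n-1}\geq b_{n-1}+10$, then \eqref{E:model} gives $G_{\alpha_n}(D_n)\geq G_{\alpha_n}(b_n)+9$. By (M1), $D_n\geq b_n+10$. Hence $\im w_n\geq D_n-1\geq b_n-1$ for all $n$, and (M3) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:quadratic}]
Write $\Lambda=\Lambda(P_\alpha)$, and let $p\in\Lambda\setminus(\oD\cup\ME(\Lambda))$. By (M4), such points exist, and $p$ is interior to a hair. Let $J$ be a closed sub-arc of the closure of that hair, which starts on $\oD$, passes $p$, and stops before the tip. By Lemma~\ref{L:model}, the closure $J^*$ of the forward orbit of $J$ is a proper subset of $\Lambda$.

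The critical orbit is dense in $\Lambda$. So neither of the closed forward invariant sets $J^*$ and $\oD$ contains the finite critical point. Every iterate of $J$ meets $\oD$, so $K=\oD\cup J^*$ is connected. Thus $K$ is a hedgehog, and $p\in\MH(P_\alpha)$.

By Theorem~\ref{T:main}(ii), $\Lambda\setminus(\oD\cup\ME(\Lambda))$ has dimension at most one. It contains an arc, so it has dimension one. Finally, $\Lambda\setminus\oD$ contains $K\setminus\oD$, which has dimension two. Hence $\dim_H\ME(\Lambda)=2$.
\end{proof}

\end{document}
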